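\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
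\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Spherical Functions and Frame Flows]{Matrix Valued Spherical Functions\\ and Brin's Conjecture on Frame Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The frame flow of a closed oriented manifold with strictly $\frac14$-pinched negative curvature is shown to be ergodic. This proves Brin's conjecture in all dimensions, and pointwise pinching is sufficient. Invariant sections are expanded according to the matrix-valued spherical functions of the pair $(\Spin(n),\Spin(n-1))$. The recurrence relation gives a first order equation for each leading component, to which a maximum principle applies. What remains is an algebraic curvature tensor, and this is excluded by a calculation along geodesics. The dimensions $7$, $8$ and $134$ are treated separately using spinors.
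\end{abstract}
\maketitle

\section{Introduction}\label{1}

Fourier analysis in the fibres of the unit tangent bundle is a standard way to bring representation theory to bear on flows in negative curvature, see e.g.\ \cite{GPSU}, \cite{CLMS}. Let $M$ be a closed connected oriented Riemannian manifold of dimension $n\ge3$ with negative sectional curvature. The frame flow moves an oriented orthonormal frame by parallel transport along the geodesic tangent to its first vector. It preserves the natural volume on the frame bundle. Unlike the geodesic flow it need not be ergodic. Compact complex hyperbolic manifolds, whose curvature lies in $[-4,-1]$, are counterexamples. Brin \cite{Brin82} conjectured that the frame flow is ergodic as soon as the curvature lies in $(-4,-1]$.

Brin and Gromov \cite{BG} proved ergodicity for odd $n\ne7$ without any pinching. In the other dimensions, with curvature in $[-1,-\delta]$, it was obtained by Brin and Karcher \cite{BK} for $\delta>0.865$, $n\neq7,8$, and by Burns and Pollicott \cite{BP} for $\delta>0.981$, $n=7,8$. The work closest to ours is that of Ceki\'c, Lefeuvre, Moroianu and Semmelmann \cite{CLMS}. Their thresholds tend to $0.277\ldots$ for $n\equiv2\bmod4$ and to $0.557\ldots$ for $n\equiv0\bmod4$, and are about $0.50$, $0.62$ and $0.58$ for $n=7$, $8$ and $134$. We also recall, but have not been able to verify, a recent announcement of the conjecture for $n=4$ and for $n\equiv2\bmod4$, $n\ne134$, with a threshold still above $\frac14$ for larger multiples of four. We claim no priority for those cases.

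In this paper we prove the conjecture for every $n$. We only assume that there is a continuous function $\kappa>0$ on $M$ such that
\begin{equation}\label{pinch}
-4\kappa(x)<\sec(\Pi)\le-\kappa(x)\qquad\text{for all $x\in M$ and all planes $\Pi\subset T_xM$,}
\end{equation}
and Theorem \ref{main} states that \emph{the frame flow is ergodic whenever \eqref{pinch} holds}. By the examples above the strict inequality cannot be relaxed.

The method comes from the paper \cite{KPR} by Koelink, van Pruijssen and Rom\'an on the pair $(\SU(2)\times\SU(2),\mathrm{diag})$, which is $(\Spin(4),\Spin(3))$. They arrange the representations containing a fixed $K$-type in a ladder, and show by a tensor product decomposition that multiplication by the fundamental spherical function is a three-term recurrence whose leading coefficient is diagonal and invertible. On a homogeneous vector bundle over the tangent sphere, the geodesic vector field is the covariant derivative followed by the same tensor product decomposition. Since the leading coefficient is diagonal, each irreducible component on the top step of an invariant section satisfies a differential equation of its own.

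The plan of producing an invariant section and showing that its top degree part vanishes is taken from \cite{CLMS}, where scalar spherical harmonics and the Pestov identity are used. Working with irreducible components allows us to use a highest weight vector and a maximum principle instead, and this gives the constant $\frac14$. Brin also conjectured that holonomy $\SO(n)$ implies ergodicity without any pinching. We do not address that question.

The paper is organized as follows. Section \ref{2} contains the ladder and the recurrence for $(\Spin(n),\Spin(n-1))$, and Section \ref{3} transfers these to the manifold. In Section \ref{4} we prove vanishing results for the leading components. In Section \ref{5} we show that there are no invariant subbundles. Section \ref{6} recalls the known reduction of the structure group and completes the proof case by case. A curvature estimate and a lemma on the six-sphere are proved in the appendices.

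\section{Spherical Functions of the pair $(\Spin(n),\Spin(n-1))$}\label{2}

Let $n\ge4$, let $G=\Spin(n)$, and let $K=\Spin(n-1)$ be the stabilizer of $e_1\in\bbR^n$, so that $G/K=S^{n-1}$. Define $E_{ij}\in\so(n)$ by $E_{ij}v=v_je_i-v_ie_j$. The elements $H_a=E_{2a,2a-1}$, $1\le a\le\lfloor n/2\rfloor$, span a maximal torus. We write $(T^\lambda,V_\lambda)$ for the irreducible unitary representation with highest weight $\lambda=\sum_a\lambda_a\varepsilon_a$, so that a highest weight vector $h$ satisfies $H_ah=i\lambda_ah$. The representation $\bbC^n$ has highest weight $\varepsilon_1$ and highest weight vector $z=e_1-ie_2$.

We use two classical rules,see e.g.\ \cite{Knapp}, \cite{Fegan}. The $K$-type $E_\mu$ occurs in $V_\lambda$ if and only if $\lambda_1-\mu_1\in\bbZ$ and
\begin{equation}\label{ladder}
\lambda_1\ge\mu_1\ge\lambda_2\ge\mu_2\ge\cdots,
\end{equation}
where the last term is taken in absolute value, and then it occurs once. The tensor product $\bbC^n\otimes V_\lambda$ is the multiplicity free sum of the $V_{\lambda\pm\varepsilon_a}$ with dominant highest weight, together with $V_\lambda$ if $n$ is odd and the last entry of $\lambda$ is positive.

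For $\lambda$ as in \eqref{ladder} let $\beta\colon E_\mu\to V_\lambda$ be an isometric $K$-intertwiner. The matrix-valued spherical function of type $\mu$ is $\Phi^\mu_\lambda(g)=\beta^*T^\lambda(g)\beta$. The translates of the columns of $g\mapsto\Phi^\mu_\lambda(g^{-1})$ span a copy of $V_\lambda$ in the space $\cP^\mu$ of $G$-finite sections of $G\times_KE_\mu\to S^{n-1}$. By Frobenius reciprocity
\[
\cP^\mu=\bigoplus_{\lambda\text{ as in \eqref{ladder}}}V_\lambda .
\]
We call the summands types. The types with a given value of $\lambda_1$ form a step of the ladder.

\begin{prop}\label{recurrence}
Define the intertwiner $m\colon\bbC^n\otimes\cP^\mu\to\cP^\mu$ by $m(e_j\otimes f)(v)=v_jf(v)$. It maps $\bbC^n\otimes V_\lambda$ into $V_{\lambda+\varepsilon_1}$ plus the types $\lambda'$ with $\lambda'_1\le\lambda_1$, and it is injective on the summand $V_{\lambda+\varepsilon_1}$ of $\bbC^n\otimes V_\lambda$.
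\end{prop}
\begin{proof}
The first statement follows from the tensor product rule. The highest weight vector $z\otimes h$ is mapped to the section $(v_1-iv_2)h(v)$. This is non-zero because $v_1-iv_2\neq0$ on a dense set.
\end{proof}

For $n=4$ this is the recurrence of \cite[Prop.~3.1]{KPR}, with the leading coefficient as in \cite[Thm.~4.8]{KPR}.

\section{Recurrence Relation for the Geodesic Vector Field}\label{3}

From now on $M$ satisfies \eqref{pinch}. We put $R(a,b)=\nabla^2_{a,b}-\nabla^2_{b,a}$ and $R_{ijpq}=\langle R(e_i,e_j)e_q,e_p\rangle$ in an orthonormal frame. Then $R_{ijij}$ is a sectional curvature and $R(e_i,e_j)=\sum_{p<q}R_{ijpq}E_{pq}$. Berger's inequality \cite{Berger} bounds $|R_{ijpq}|$, for four distinct indices, by $\frac23(\max\sec-\min\sec)$. Hence
\begin{equation}\label{berger}
|R_{ijpq}|<2\kappa\qquad\text{for distinct } i,j,p,q.
\end{equation}

Let $FM$ be the oriented frame bundle, or a spin structure when half-integral weights occur. Let $B_1,\dots,B_n$ be its standard horizontal vector fields, so that $B_1$ generates the frame flow. Sections of $V_\lambda M=FM\times_GV_\lambda$ are equivariant functions on $FM$, and $B_jf=\nabla_{e_j}f$.

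A $K$-type $\mu$ defines a bundle $FM\times_KE_\mu$ over the unit tangent bundle $\pi\colon SM\to M$. For integral $\mu$ it consists of tensors on $v^\perp$, $v\in SM$. The field $B_1$ acts on its sections by an operator $X$. We call a smooth section $f$ \emph{invariant} if $Xf=0$, that is, if $f(\gamma'(t))$ is parallel along every unit speed geodesic $\gamma$. Since the geodesic flow has a dense orbit, invariant scalar functions are constant.

\begin{theorem}[{\cite[Thm.~4.1]{GPSU}}]\label{finite}
Let $E$ be a Hermitian bundle with unitary connection over a closed manifold of negative curvature. A smooth section $f$ of $\pi^*E$ with $Xf=0$ is polynomial of bounded degree on the fibres of $SM$.
\end{theorem}

Embed $E_\mu$ in a representation of $G$ and apply Theorem \ref{finite}. It follows that an invariant section is a finite sum $f=\sum_\lambda f_\lambda$, where $\lambda$ satisfies \eqref{ladder} and $f_\lambda$ is a smooth section of $V_\lambda M$. Moreover $Xf=\sum_\lambda m(\nabla f_\lambda)$.

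\begin{definition}
For a section $u$ of $V_\lambda M$ let $Tu$ be the projection of $\nabla u$ on the summand $V_{\lambda+\varepsilon_1}$ of $\bbC^n\otimes V_\lambda$. A component $f_\lambda\not\equiv0$ of an invariant section $f$ is \emph{leading} if $\lambda_1$ is maximal among the components that do not vanish identically.
\end{definition}

\begin{cor}\label{leading}
Every leading component of an invariant section satisfies $Tf_\lambda=0$.
\end{cor}
\begin{proof}
By Proposition \ref{recurrence} the component of $Xf$ of type $\lambda+\varepsilon_1$ is $m(Tf_\lambda)$, and $m$ is injective on this summand.
\end{proof}

For a section $u$ of $V_\lambda M$ we define $\phi_u=\langle u,h\rangle$, a complex function on $FM$. The orbit of $h$ spans $V_\lambda$, so $\phi_u$ determines $u$. The orbit of $z\otimes h$ spans $V_{\lambda+\varepsilon_1}$, so
\begin{equation}\label{CR}
Tu=0\quad\Longleftrightarrow\quad(B_1+iB_2)\phi_u=0 .
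\end{equation}

\section{The Leading Components}\label{4}

The first result is in the spirit of the vanishing theorem of Kobayashi and Wu \cite{KW}, with \eqref{CR} in place of the Cauchy--Riemann equations.

\begin{theorem}\label{max}
Let $\lambda\ne0$ satisfy $\lambda_1\ge2\sum_{a\ge2}|\lambda_a|$. Then a section $u$ of $V_\lambda M$ with $Tu=0$ vanishes identically.
\end{theorem}
\begin{proof}
Suppose not. Put $\phi=\phi_u$ and choose a frame at which $|\phi|$ attains its maximum on $FM$. At this frame consider the complex linear functional $\ell(\xi)=\langle\xi u,h\rangle/\phi$ on $\so(n,\bbC)$. The vertical derivatives of $|\phi|^2$ vanish, so $\ell$ is purely imaginary on $\so(n)$, that is, $\ell(\bar\xi)=-\overline{\ell(\xi)}$. If $\xi$ is a negative root vector, its adjoint annihilates $h$, so $\ell(\xi)=0$. By conjugation $\ell$ vanishes on all root vectors. Finally $\ell(H_a)=i\lambda_a$.

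The torus component of $R(e_1,e_2)$ is $-\sum_aR_{1,2,2a-1,2a}H_a$. Applying $B_1-iB_2$ to \eqref{CR} gives, at the chosen frame,
\[
(B_1^2+B_2^2)\phi=-i[B_1,B_2]\phi=-i\,\ell(R(e_1,e_2))\,\phi=c\,\phi,
\qquad c=-\sum_a\lambda_aR_{1,2,2a-1,2a}.
\]
We have $-R_{1212}\ge\kappa$ and $\lambda_1>0$. So \eqref{berger} and the hypothesis on $\lambda$ give $c>0$. Then $(B_1^2+B_2^2)|\phi|^2\ge2c|\phi|^2>0$, which is impossible at a maximum.
\end{proof}

In dimensions $7$ and $8$ we need a few weights which Theorem \ref{max} does not cover. Let $\Sigma$ be the complex spinor module, on which vectors act as skew-adjoint operators with $v\cdot v=-|v|^2$. Let $\cM_k$ be the space of homogeneous polynomials $u\colon\bbR^n\to\Sigma$ of degree $k$ with $\sum_je_j\partial_ju=0$. These polynomials are harmonic. The irreducible summands of $\cM_k$ have highest weights
\begin{equation}\label{spinweights}
(k+\tfrac12,\tfrac12,\tfrac12)\quad(n=7),\qquad(k+\tfrac12,\tfrac12,\tfrac12,\pm\tfrac12)\quad(n=8).
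\end{equation}
On the sphere the $\Sigma$-valued polynomials decompose as $\bigoplus_k(\cM_k\oplus v\cdot\cM_k)$, see \cite{DSS}. We use the real part $(\cdot,\cdot)$ of the inner product of $L^2(S^{n-1},\Sigma)$. The element $E_{ij}$ acts by $L_{ij}+\sigma_{ij}$, where $L_{ij}=v_i\partial_j-v_j\partial_i$ and $\sigma_{ij}=-\frac14[e_i,e_j]$. For $\theta\in[0,1]$ put $A_{ij}=L_{ij}+\theta\sigma_{ij}$ and
\begin{equation}\label{Q}
\cQ_\theta(u)=\sum_{i<j}\bigl(R(e_i,e_j)u,A_{ij}u\bigr),\qquad u\in\cM_k .
\end{equation}

\begin{lemma}\label{estimate}
If $n\in\{7,8\}$ and $k\in\{0,1\}$, then $\cQ_{1/2}$ is negative definite on $\cM_k$ at every point of $M$. If $n=8$ and $k=2$, the same is true for $\cQ_0$.
\end{lemma}

The proof is given in Appendix \ref{A}. The next result is a Weitzenb\"ock formula, computed with conformal weights as in \cite{Fegan}, \cite{SW}.

\begin{prop}\label{bochner}
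Let $(n,k,\theta)$ be as in Lemma \ref{estimate} and let $\lambda$ be as in \eqref{spinweights}. Let $u$ be a local section of $V_\lambda M$ with $Tu=0$, and put $Y=\sum_{i,j}(A_{ij}\nabla_{e_j}u,u)\,e_i$. There are constants $c,C>0$, depending only on $M$, such that
\[
|Y|\le C|u||\nabla u|,\qquad\dv Y\ge c|u|^2 .
\]
If $k\le1$, then even $\dv Y\ge c(|u|^2+|\nabla u|^2)$.
\end{prop}
\begin{proof}
The bound on $|Y|$ is clear. The $A_{ij}$ are skew-adjoint and skew in $i,j$, so
\[
\dv Y=(W_\theta\nabla u,\nabla u)-\cQ_\theta(u),\qquad W_\theta=\sum_{i<j}E_{ij}\otimes A_{ij}.
\]
By Lemma \ref{estimate} and compactness of $M$ it suffices to prove the following. On the complement of $V_{\lambda+\varepsilon_1}$ in $\bbC^n\otimes V_\lambda$ the form defined by $W_\theta$ is non-negative, and it is positive if $\theta>0$. The decomposition is multiplicity free, so we can check this on each summand.

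The Casimir eigenvalue on $V_\lambda$ is $c_\lambda=\sum_a\lambda_a(\lambda_a+n-2a)$, and $W_1$ acts on the summand $V_{\lambda'}$ by $\frac12(c_\lambda+n-1-c_{\lambda'})$. The complement contains one summand with $c_{\lambda'}=c_\lambda$, on which $W_1=\frac{n-1}2$. For $k\geq1$ it also contains $V_{\lambda-\varepsilon_1}$, on which $W_1=\lambda_1+n-2$, and $V_{\lambda+\varepsilon_2}$, on which $W_1=\frac12$. There are no other summands.

Now $W_\theta=W_1-(1-\theta)W'$ with $W'=\sum_{i<j}E_{ij}\otimes\sigma_{ij}$. On $\bbC^n\otimes\Sigma$ the operator $W'$ has the eigenvalues $-\frac12$ and $\frac{n-1}2$, the latter on a copy of $\Sigma$. So the form is at least $\theta\frac{n-1}2$ on the first two summands. The weight $\lambda+\varepsilon_2$ is not of the form \eqref{spinweights}, hence it is not the highest weight of a type of $\Sigma$-valued polynomials. Therefore $W'=-\frac12$ on the third summand, and there $W_\theta>0$.
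\end{proof}

\begin{cor}\label{nospinor}
If $n=8$ and $M$ is spin, there is no non-zero invariant section of type $\mu=(\frac12,\frac12,\frac12)$.
\end{cor}
\begin{proof}
By \eqref{ladder} a leading component $u$ has a weight as in \eqref{spinweights}, and $Tu=0$ by Corollary \ref{leading}. For $k\ge3$ Theorem \ref{max} gives $u=0$. For $k\le2$ we integrate $\dv Y\ge c|u|^2$ over $M$.
\end{proof}

\section{Invariant Subbundles}\label{5}

In this section $n\geq4$ is even. By an \emph{invariant projection} we mean an invariant field of orthogonal projections $P(v)$ of $v^\perp$ of rank $r$ with $0<r<n-1$. We show that there is none.

\begin{lemma}\label{quadratic}
If an invariant projection exists, then there is one of the form
\begin{equation}\label{PK}
\langle P(v)a,b\rangle=\cK(v,a,v,b),
\end{equation}
where $\cK$ is a smooth field of algebraic curvature tensors on $M$, and with $r\le n-1-r$.
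\end{lemma}
\begin{proof}
If $P_0$ is an invariant projection, then $P_0(v)+P_0(-v)$ is invariant, so its eigenvalues are constant. If it were scalar it would be the identity, which is excluded by its even trace, since $n-1$ is odd. One of its spectral projections is therefore an invariant projection $P$ with $P(-v)=P(v)$. Replacing $P$ by $I-P$ we may assume $r\le n-1-r$.

The traceless part $f$ of $P$ is an invariant section of type $\mu=(2,0,\dots,0)$. By \eqref{ladder} its components have weights $\lambda=(k,j,0,\dots,0)$ with $k\ge2\ge|j|$, where $j<0$ occurs only for $n=4$. The element $-I\in\SO(n)$ acts on $V_\lambda$ by $(-1)^{k+j}$ and fixes $f$, so $k+j$ is even. By Corollary \ref{leading} and Theorem \ref{max} every leading component has $k<2|j|$. This leaves only $(k,j)=(2,\pm2)$. So the top step of $f$ is the bottom step of the ladder, all components are leading, and all have $(k,j)=(2,\pm2)$.

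These types make up the complexified space of Weyl tensors $W$. The map $W\mapsto W(v,\cdot,v,\cdot)$ embeds this space in $\cP^\mu$. By multiplicity one $f$ lies in the image. Adding a multiple of the curvature tensor of the unit sphere to $W$ gives \eqref{PK}.
\end{proof}

We use \eqref{PK} to extend $P$ to a quadratic map $T_xM\to\End(T_xM)$. Then $P(v)v=0$ and $P(v)^2=|v|^2P(v)$. For a unit vector $v$ let $E(v)$ be the image of $P(v)$ and let $E'(v)=v^\perp\cap\ker P(v)$. For orthonormal $a,b$ we have $\langle P(a)b,b\rangle=\langle P(b)a,a\rangle$. Hence
\begin{equation}\label{duality}
b\in E(a)\iff a\in E(b),\qquad b\in E'(a)\iff a\in E'(b).
\end{equation}
This is a simple case of Raki\'c's duality principle \cite{Rakic}. For $y\in E(v)$ and $u\in E'(v)$ define a vector $w(y,u)$ by
\begin{equation}\label{defw}
\langle w(y,u),e\rangle=\langle\partial_eP(v)y,u\rangle=\cK(e,y,v,u)+\cK(v,y,e,u).
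\end{equation}

\begin{lemma}\label{unit}
If $y\in E(v)$ and $u\in E'(v)$ are unit vectors, then $w(y,u)$ is a unit vector orthogonal to $v$, $y$ and $u$.
\end{lemma}
\begin{proof}
By \eqref{duality} we have $P(y)v=v$ and $P(u)v=0$. Taking $e=v,y,u$ in \eqref{defw} gives $2\langle P(v)y,u\rangle$, $-\langle P(y)v,u\rangle$ and $-\langle P(u)v,y\rangle$, and all three vanish.

Differentiating $P(v)^2u=|v|^2P(v)u$ shows that $\partial_eP(v)u\in E(v)$. For $v_s=v+se$ we have
\[
|P(v_s)u|^2=|v_s|^2\langle P(u)v_s,v_s\rangle=s^2|v_s|^2\langle P(u)e,e\rangle,
\]
so $|\partial_eP(v)u|^2=\langle P(u)e,e\rangle$. The map $A\colon E(v)\to T_xM$, $y\mapsto w(y,u)$, has adjoint $e\mapsto\partial_eP(v)u$. Thus $AA^*=P(u)$, a projection of rank $r=\dim E(v)$. Hence $A$ is an isometry.
\end{proof}

For $r=1$ the next lemma reduces to Gray's curvature identity for nearly K\"ahler manifolds \cite{Gray}.

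\begin{lemma}\label{jacobi}
With $y,u$ as in Lemma \ref{unit} and $w=w(y,u)$ we have $\langle R(v,w)y,u\rangle\ge\kappa$.
\end{lemma}
\begin{proof}
Invariance means $(\nabla_vP)(v)=0$ for all $v$. Differentiating along $M$ gives $(\nabla^2_{e,v}P)(v)=0$. Polarizing first and then differentiating along $M$ gives $\partial_e(\nabla^2_{v,v}P)(v)=-(\nabla^2_{v,e}P)(v)$, where $\partial_e$ acts on the last argument only. By the Ricci identity
\begin{equation}\label{second}
\partial_e(\nabla^2_{v,v}P)(v)=-(R(v,e)\cdot P)(v)=\partial_{R(v,e)v}P(v)-[R(v,e),P(v)].
\end{equation}
Transport $y$ and $u$ in parallel along the geodesic $\gamma$ with $\gamma'(0)=v$. They stay in $E(\gamma')$ and $E'(\gamma')$, so $w(t)$ is a unit vector field along $\gamma$. Apply \eqref{second} to $y$, pair with $u$, and take $e=w$. We obtain
\[
-|w'|^2=\langle w'',w\rangle=-\sec(v\wedge w)-\langle R(v,w)y,u\rangle ,
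\]
and the lemma follows from \eqref{pinch}.
\end{proof}

\begin{theorem}\label{noprojection}
If $n\geq4$ is even, there is no invariant projection.
\end{theorem}
\begin{proof}
Take $P$ as in Lemma \ref{quadratic}, a unit vector $v$ and a unit vector $y\in E(v)$. Since $w(y,u)\perp y$, the requirement $w(y,u)\perp E(v)$ consists of $r-1$ linear conditions on $u$. As $\dim E'(v)\ge r$, it holds for some unit vector $u\in E'(v)$. Then $u'=w(y,u)$ lies in $E'(v)$, and $v,y,u,u'$ are orthonormal by Lemma \ref{unit}.

By the same lemma the form $(a,b)\mapsto\langle w(y,a),b\rangle$ on $E'(v)$ is skew. Hence $\langle w(y,u'),u\rangle=-1$, and so $w(y,u')=-u$. Applying Lemma \ref{jacobi} to $u$ and to $u'$, and using the Bianchi identity, we find
\[
2\kappa\le\langle R(v,u')y,u\rangle-\langle R(v,u)y,u'\rangle=-\langle R(v,y)u,u'\rangle .
\]
This contradicts \eqref{berger}.
\end{proof}

\section{Ergodicity of the Frame Flow}\label{6}

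We use the following reduction. Its dynamical part goes back to Brin \cite{Brin82}; for the smoothness see \cite{Lef}. Its topological part rests on the results of Leonard \cite{Leonard} and of \v Cadek and Crabb \cite{CC} on structure groups of spheres.

\begin{theorem}[{\cite{BG}, \cite[\S3]{CLMS}}]\label{reduction}
Suppose that the frame flow of a closed oriented negatively curved manifold of dimension $n\ge3$ is not ergodic. After passing to a finite cover, the $\SO(n-1)$-bundle $FM\to SM$ has a smooth flow-invariant reduction to a closed subgroup $H$, where one of the following holds:
\begin{enumerate}
\item $n$ is even and $H$ acts reducibly on $\bbR^{n-1}$;
\item $n=134$ and $H$ is contained in the adjoint group of $E_7$, acting on its Lie algebra;
\item $n=8$ and $H\subset G_2$;
\item $n=7$ and $H\subset\U(3)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{main}
Let $M$ be a closed connected oriented Riemannian manifold of dimension $n\ge3$ satisfying \eqref{pinch}. Then the frame flow of $M$ is ergodic.
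\end{theorem}

Condition \eqref{pinch} passes to finite covers, so it suffices to exclude the four cases of Theorem \ref{reduction}.

\subsection{The reducible case}
A proper non-zero $H$-stable subspace of $\bbR^{n-1}$ defines an invariant projection. This contradicts Theorem \ref{noprojection}.

\subsection{The case $n=134$}
Restricting to a fibre of $SM$ gives a reduction of the tangent bundle of $S^{133}$ to the adjoint group of $E_7$. We show that there is no such reduction, by adapting Atiyah's argument \cite{Atiyah} on the Kervaire semi-characteristic.

Let $\mathfrak g$ be the compact Lie algebra of type $E_7$. The even Clifford algebra $\Cl^0(\mathfrak g)\otimes\bbC$ is the endomorphism algebra of the spinor module. As a $\mathfrak g$-module the latter has character $2^3\prod_{\alpha>0}(e^{\alpha/2}+e^{-\alpha/2})$. By Weyl's character formula it is the sum of eight copies of one irreducible module. So the invariants in $\Cl^0(\mathfrak g)$ form a real $C^*$-algebra with complexification $M_8(\bbC)$, which is $M_8(\bbR)$ or $M_4(\mathbb H)$. In both cases there is an invariant element $I$ with $I^2=-1$ and $I^*=-I$. Given the reduction, right multiplication by $I$ is an orthogonal complex structure on the real bundle $\Cl^0(TS^{133})=\Lambda^{\mathrm{even}}T^*S^{133}$.

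Let $D$ be $d+d^*$ followed by left Clifford multiplication by the volume element. In dimension $133$ the volume element is central with square $-1$. So $D$ is a real skew-adjoint elliptic operator on even forms, and its kernel consists of the constants. Its symbol is a left multiplication and commutes with $I$. Hence $\frac12(D+IDI^{-1})$ is skew-adjoint with the same symbol. It commutes with $I$, so its kernel has even dimension. But for real skew-adjoint elliptic operators the parity of this dimension depends only on the symbol \cite{AS}. This is a contradiction.

\subsection{The case $n=8$}
The group $G_2$ lifts to $\Spin(7)$, where it fixes a non-zero spinor. So the reduction defines a spin structure on $\pi^*TM$ and a nowhere vanishing section of type $(\frac12,\frac12,\frac12)$. The fibres of $\pi$ are $7$-spheres, so $\pi^*$ is an isomorphism on $H^1$ and $H^2$ with coefficients in $\bbZ/2$. Therefore this spin structure is the pull-back of one on $M$. The frame flow preserves the $G_2$-bundle, and by uniqueness of path lifting its lift preserves the lifted $G_2$-bundle. Thus the section is invariant, contrary to Corollary \ref{nospinor}.

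\subsection{The case $n=7$}
Here there is an invariant orthogonal complex structure on $v^\perp$. Let $\omega(v)$ be its $2$-form, a section of type $\mu=(1,1,0)$.

We first note that $\omega$ is odd. The form $\omega(v)+\omega(-v)$ is invariant, so its Pfaffian and its rank are constant. The Pfaffian is odd in $v$, because $v$ and $-v$ induce opposite orientations on $v^\perp$. So it vanishes, and the kernel of the form is a non-zero subbundle of $TS^6$ on each fibre. Since $TS^6$ has non-zero Euler class and $S^6$ has no cohomology in intermediate degrees, the kernel is all of $TS^6$. Thus $\omega(-v)=-\omega(v)$.

For $u,u'\in V_\lambda$ let $u\odot u'$ be the projection of $u\otimes u'$ on $V_{2\lambda}$. It is characterized by
\begin{equation}\label{cartan}
\langle u\odot u',gh\otimes gh\rangle=\langle u,gh\rangle\langle u',gh\rangle,\qquad g\in G.
\end{equation}
Matrix coefficients are real analytic on the connected group $G$. So $u\odot u'\ne0$ for non-zero $u,u'$, and $|u\odot u'|$ is comparable to $|u||u'|$. It follows that $u\mapsto u\odot u$ is a double covering of a submanifold by $V_\lambda\setminus\{0\}$. The next lemma is proved in Appendix \ref{B}.

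\begin{lemma}\label{square}
Let $\omega$ be the $2$-form of an orthogonal almost complex structure on $S^6$, and suppose that $\omega$ is polynomial and odd. Then the top step of $\omega$ has first entry $2k+1$ for some $k\ge0$. With $\lambda=(k+\frac12,\frac12,\frac12)$, the component of $\omega$ in $V_{2\lambda}$ equals $u\odot u$ for some $u\in V_\lambda\setminus\{0\}$.
\end{lemma}

Let $k$ be the largest integer obtained in this way from the fibres of $SM$, and put $f=\omega_{2\lambda}$. This is a leading component, so $Tf=0$, and each of its values is of the form $u\odot u$. Since $2\lambda=(2k+1,1,1)$, Theorem \ref{max} shows that $k\le1$.

On the open set $\Omega=\{f\ne0\}$ we can write $f=u\odot u$ locally, using a local spin structure, with $u$ smooth and unique up to sign. By \eqref{cartan} we have $\phi_f=\phi_u^2$, and $\phi_u\ne0$ on a dense set. So $Tu=0$ by \eqref{CR}. The vector field $Y$ of Proposition \ref{bochner} and the functions $r=|u|$ and $|\nabla u|$ are well defined on $\Omega$. Here $r^2$ is comparable to $|f|$, and $r|\nabla u|$ is bounded by a multiple of $|\nabla f|$.

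It remains to integrate over $\Omega$. With $c,C$ as in Proposition \ref{bochner} put $p=c/(2C)$. For $\epsilon>0$ the function $\chi=(r^p-\epsilon^p)_+$ is Lipschitz with compact support in $\Omega$. Therefore
\[
0=\int\bigl(\chi\dv Y+\langle\nabla\chi,Y\rangle\bigr)\ge c\int_{r>\epsilon}\Bigl(\chi r^2+\bigl(\tfrac12r^p-\epsilon^p\bigr)|\nabla u|^2\Bigr).
\]
The coefficient of $|\nabla u|^2$ is non-negative for $r\ge2^{1/p}\epsilon$. With constants $C_1,C_2$ independent of $\epsilon$ we get
\begin{equation}\label{cutoff}
\int\chi r^2\le\epsilon^p\int_{\epsilon<r<2^{1/p}\epsilon}|\nabla u|^2\le C_1\epsilon^{p-2}\int_{|f|<C_2\epsilon^2}|\nabla f|^2 .
\end{equation}
For a smooth real function $g$ on $M$, pairing $\Delta g$ with the truncation of $g$ at $\pm\eta$ gives $\int_{|g|<\eta}|dg|^2\le\eta\int|\Delta g|$. Apply this to the coordinates of $f$ in an embedding of $V_{2\lambda}M$ in a trivial bundle. It follows that the last integral in \eqref{cutoff} is $O(\epsilon^2)$. Letting $\epsilon\to0$ we find $\int_\Omega r^{p+2}=0$, whereas $\Omega$ is not empty. This contradiction completes the proof of Theorem \ref{main}.\qed

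\appendix

\section{Proof of the curvature estimate}\label{A}

\begin{proof}[Proof of Lemma \ref{estimate}]
Fix a point of $M$ and $u\in\cM_k$ with $(u,u)=1$. Put $\nu=n+2k$. Integrals are over $S^{n-1}$, repeated indices are summed, and $\langle\cdot,\cdot\rangle$ is the real part of the inner product of $\Sigma$. Define
\begin{gather*}
\cA=\int R_{ijpq}v_iv_p\langle\partial_ju,\partial_qu\rangle,\qquad
\cB=-\frac14\int R_{ijpq}v_i\langle\partial_ju,e_pe_qu\rangle,\\
\cC=\int R_{ijpq}v_iv_p\langle\partial_ju,e_qvu\rangle,\qquad
\mathcal H=\int R_{ijpq}v_iv_p\langle\partial_j\partial_qu,u\rangle,\\
\rho_1=\int\Ric_{ij}v_i\langle\partial_ju,u\rangle,\qquad
\rho_2=\int\Ric(v,v)|u|^2 .
\end{gather*}
Expanding \eqref{Q} and using $R_{ijpq}e_ie_je_pe_q=-2\,\scal$ we get
\begin{equation}\label{A1}
\cQ_\theta(u)=\cA+(1+\theta)\cB+\tfrac\theta8\scal .
\end{equation}
For $k=0$ only the last term is present, which proves the lemma in that case. For $k\geq1$ we rewrite \eqref{A1} in terms of sectional curvatures.

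Since the $L_{ij}$ are skew-adjoint, $\cA=-R_{ijpq}(v_i\partial_j(v_p\partial_qu),u)=\rho_1-\mathcal H$. For a homogeneous polynomial $g$ of degree $d$ the divergence theorem gives
\begin{equation}\label{A2}
(n+d-1)\int v_lg=\int\partial_lg .
\end{equation}
Hence $\nu\rho_2=\scal+2\rho_1$. Next write $vu=v_le_lu$ in $\cC$ and apply \eqref{A2}. Because $e_l\partial_lu=0$, we obtain
\[
\nu\,\cC=\int\Bigl(R_{ljpq}v_p\langle\partial_ju,e_qe_lu\rangle+R_{ijlq}v_i\langle\partial_ju,e_qe_lu\rangle+R_{ijpq}v_iv_p\langle\partial_l\partial_ju,e_qe_lu\rangle\Bigr).
\]
In the first term the part $q=l$ gives $\rho_1$. By the Bianchi identity the part of $R_{ljpq}$ that is skew in $q,l$ equals $-\frac12R_{pjql}$, and it gives $2\cB$. The second term is $4\cB$. In the third we use $e_qe_l=-e_le_q-2\delta_{ql}$ and $e_l\partial_l\partial_ju=0$, and find $-2\mathcal H$. Thus $\nu\,\cC=6\cB+2\cA-\rho_1$, and \eqref{A1} becomes
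\begin{equation}\label{A3}
6\cQ_\theta(u)=(4-2\theta)\cA+(1+\theta)\nu\,\cC+\tfrac34\theta\nu\rho_2+(1-\tfrac\theta2)\rho_1 .
\end{equation}

For real $b$ put
\[
\cD(b)=\cA+2b\,\cC+b^2\rho_2=\int R_{ijpq}v_iv_p\,\langle\partial_ju+be_jvu,\ \partial_qu+be_qvu\rangle .
\]
The integrand is the trace of the Jacobi operator on $v^\perp$ against a Gram matrix. For the curvature tensor of the unit sphere $\cD(b)$ equals $d(b)=k(k+n-2)+2bk+b^2(n-1)$, which is positive. So \eqref{pinch} gives
\begin{equation}\label{A4}
\kappa\,d(b)\le-\cD(b)<4\kappa\,d(b).
\end{equation}

Let $k=1$ and $n\le8$. Then $\mathcal H=0$, so $\rho_1=\cA$, and $\nu\le10$. By \eqref{A3}
\[
16\cQ_{1/2}(u)=10\cA+4\nu\,\cC+\nu\rho_2=\tfrac\nu2\bigl(3\cD(1)-\cD(-1)\bigr)+(10-\nu)\cD(0).
\]
Since $d(1)=2n$ and $d(-1)=2n-4$, we get from \eqref{A4} that $-16\cQ_{1/2}(u)>\nu(8-n)\kappa\ge0$.

Let $k=2$ and $n=8$. By \eqref{A3}
\[
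60\cQ_0(u)=40\cA+120\,\cC+10\rho_1=49\,\cD(\tfrac67)-9\,\cD(-2)+10\rho_1 .
\]
Here $49\,d(\frac67)=1204$ and $d(-2)=36$. By \eqref{A2} and the orthogonality of harmonic polynomials of different degrees, the matrix $\int v_i\langle\partial_ju,u\rangle$ is a positive multiple of the Gram matrix $\int\langle\partial_ju,\partial_iu\rangle$. Its trace is $k=2$, so $-\rho_1\ge14\kappa$. Therefore $-60\cQ_0(u)>(1204-1296+140)\kappa>0$.
\end{proof}

\section{Polynomial almost complex structures on $S^6$}\label{B}

\begin{proof}[Proof of Lemma \ref{square}]
Let $\Sigma_\bbR=\bbR^8$ be the real spinor module. In a suitable orthonormal basis $e_1,\dots,e_6$ of $v^\perp$, Clifford multiplication by $\omega(v)$ is $e_1e_2+e_3e_4+e_5e_6$. Its square is $-9$ on the plane $\cL_v$ where the three terms agree, and $-1$ on $\cL_v^\perp$. So the projection $\Pi(v)=-\frac18(1+\omega(v)^2)$ on $\cL_v$ is polynomial and even in $v$. On $\cL_v$ each of the three terms acts as $\pm v$. The other products of two distinct vectors among $e_1,\dots,e_6,v$ map $\cL_v$ to $\cL_v^\perp$. Hence, for every unit vector $\psi\in\cL_v$ and all orthogonal $a,b\in\bbR^7$,
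\begin{equation}\label{B1}
\omega(v)(a,b)=\pm\langle ab\,\psi,v\psi\rangle ,
\end{equation}
where the sign is constant by continuity.

Let $i$ act on $\cL_v$ as $v$. The polynomial sections of $\cL$ then form a projective module of rank one over $A=\bbC[v]/(\sum v_j^2-1)$, isomorphic to the image of the idempotent $\frac12\Pi(1-iv)$ on $A^8$. The spectrum of $A$ is the complement of an irreducible hyperplane section in the smooth projective quadric of dimension six. This section generates the class group of the quadric \cite[\S II.6]{Hartshorne}. So $A$ has trivial Picard group and its units are constant.

Let $\psi$ generate the module. Writing $\Pi s=g_s\psi$ for $s$ in an orthonormal basis of $\Sigma_\bbR$ gives $2=|\psi|^2\sum_s|g_s|^2$ on $S^6$. Thus $|\psi|^2$ is a unit, and we may assume $|\psi|=1$. The section $\psi(-v)$ equals $g\psi$ with $g\bar g=1$, so $g$ is constant: $\psi(-v)=e^{\alpha v}\psi(v)$ for some $\alpha\in\bbR$. Replacing $\psi$ by $e^{\alpha v/2}\psi$ makes $\psi$ even. Then $\psi=\sum_{j\le k}v^ju_j$ with $u_j\in\cM_j$ and $u_k\ne0$, where $v^j$ is a Clifford power. Finally we replace $\psi$ by $v^{-k}\psi$. It is now $u_k$ plus types with first entry at most $k-\frac12$.

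The right hand side of \eqref{B1} is an equivariant quadratic expression in $\psi$, which we extend complex bilinearly. In a tensor product the first entries of the highest weights add at most. So every type of $\omega$ has first entry at most $2k+1$, and the component in $V_{2\lambda}$ depends only on $u_k$. By Schur's lemma it is a constant multiple of $u_k\odot u_k$.

To see that the constant is not zero, take the highest weight vector $(v_1-iv_2)^ks$ of $\cM_k$, where $s$ is a highest weight spinor. Its image is $\pm(v_1-iv_2)^{2k}\langle ab\,s,vs\rangle$, which has weight $2\lambda$ and is a highest weight vector if it is non-zero. The symmetric endomorphisms of $\Sigma_\bbR$ are spanned by the identity and the products of three orthogonal vectors, and $\langle s,s\rangle=0$. So $\langle ab\,s,vs\rangle$ does not vanish identically. Absorbing a square root of the constant in $u_k$ gives the lemma.
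\end{proof}

\begin{thebibliography}{99}

\bibitem{Atiyah} M.~F.~Atiyah, \emph{Vector fields on manifolds}, Arbeitsgemeinschaft f\"ur Forschung des Landes Nordrhein-Westfalen \textbf{200}, Westdeutscher Verlag, 1970.

\bibitem{AS} M.~F.~Atiyah, I.~M.~Singer, \emph{The index of elliptic operators V}, Ann. of Math. \textbf{93} (1971).

\bibitem{Berger} M.~Berger, \emph{Sur quelques vari\'et\'es riemanniennes suffisamment pinc\'ees}, Bull. Soc. Math. France \textbf{88} (1960).

\bibitem{Brin82} M.~Brin, \emph{Ergodic theory of frame flows}, in: Ergodic Theory and Dynamical Systems II, Progr. Math. \textbf{21}, Birkh\"auser, 1982.

\bibitem{BG} M.~Brin, M.~Gromov, \emph{On the ergodicity of frame flows}, Invent. Math. \textbf{60} (1980).

\bibitem{BK} M.~Brin, H.~Karcher, \emph{Frame flows on manifolds with pinched negative curvature}, Compositio Math. \textbf{52} (1984).

\bibitem{BP} K.~Burns, M.~Pollicott, \emph{Stable ergodicity and frame flows}, Geom. Dedicata \textbf{98} (2003).

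\bibitem{CC} M.~\v Cadek, M.~Crabb, \emph{$G$-structures on spheres}, Proc. London Math. Soc. \textbf{93} (2006).

\bibitem{CLMS} M.~Ceki\'c, T.~Lefeuvre, A.~Moroianu, U.~Semmelmann, \emph{On the ergodicity of the frame flow on even-dimensional manifolds}, Invent. Math. \textbf{238} (2024).

\bibitem{DSS} R.~Delanghe, F.~Sommen, V.~Sou\v cek, \emph{Clifford Algebra and Spinor-Valued Functions}, Kluwer, 1992.

\bibitem{Fegan} H.~D.~Fegan, \emph{Conformally invariant first order differential operators}, Quart. J. Math. Oxford \textbf{27} (1976).

\bibitem{Gray} A.~Gray, \emph{Nearly K\"ahler manifolds}, J. Differential Geom. \textbf{4} (1970).

\bibitem{GPSU} C.~Guillarmou, G.~P.~Paternain, M.~Salo, G.~Uhlmann, \emph{The X-ray transform for connections in negative curvature}, Comm. Math. Phys. \textbf{343} (2016).

\bibitem{Hartshorne} R.~Hartshorne, \emph{Algebraic Geometry}, Springer, 1977.

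\bibitem{Knapp} A.~W.~Knapp, \emph{Lie Groups Beyond an Introduction}, 2nd ed., Birkh\"auser, 2002.

\bibitem{KW} S.~Kobayashi, H.~Wu, \emph{On holomorphic sections of certain hermitian vector bundles}, Math. Ann. \textbf{189} (1970).

\bibitem{KPR} E.~Koelink, M.~van Pruijssen, P.~Rom\'an, \emph{Matrix valued orthogonal polynomials related to $(\SU(2)\times\SU(2),\mathrm{diag})$}, Int. Math. Res. Not. (2012).

\bibitem{Lef} T.~Lefeuvre, \emph{Isometric extensions of Anosov flows via microlocal analysis}, Comm. Math. Phys. \textbf{399} (2023).

\bibitem{Leonard} P.~Leonard, \emph{$G$-structures on spheres}, Trans. Amer. Math. Soc. \textbf{157} (1971).

\bibitem{Rakic} Z.~Raki\'c, \emph{On duality principle in Osserman manifolds}, Linear Algebra Appl. \textbf{296} (1999).

\bibitem{SW} U.~Semmelmann, G.~Weingart, \emph{The Weitzenb\"ock machine}, Compos. Math. \textbf{146} (2010).

\end{thebibliography}

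\end{document}
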